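\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\e}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fw}{\mathfrak{w}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The optimal order of growth in finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generating set $A$ of a finite simple group $L$ of Lie type of rank $r$ satisfies $A^3=L$ or $|A^3|\gg_r|A|^{1+c/r^2}$, where $c>0$ is absolute. The order $1/r^2$ is best possible. For sets which lie in no hypersurface of small degree the right order is $1/r$.
\par
As a consequence, every connected Cayley graph of $L$ has diameter at most $C(r)(\log|L|)^{O(r)}$. The exponents known before were at least quadratic in $r$.
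\end{abstract}
\maketitle

\section{Introduction}

For a symmetric generating set $S$ of a finite group $L$ we write $\Gamma(L,S)$ for the Cayley graph. Its diameter is the least $d$ such that each element of $L$ is a product of at most $d$ elements of $S$. The central problem about this number was posed in \cite{BS}.

\begin{conj}[Babai]
There is an absolute constant $c$ such that $\diam\Gamma(L,S)\le(\log|L|)^c$ whenever $L$ is a non-abelian finite simple group.
\end{conj}

The first case, $L=PSL(2,p)$, is due to Helfgott \cite{He}. For groups of Lie type of rank $r$, Pyber and Szab\'o \cite{PS0,PS} and independently Breuillard, Green and Tao \cite{BGT} obtained a bound $C(r)(\log|L|)^{c(r)}$. The best values of $c(r)$ so far are those of Bajpai, Dona and Helfgott. For untwisted classical groups they reach $O(r^2\log r)$ in \cite{BDH2}, and $O(r^2)$ in \cite{BDH1} provided that the characteristic is large compared with $r$. Results of other kinds are the bound $q^{O(r\log^2r)}$ of \cite{HMPQ}, which is useful for a small field size $q$, and the uniform expansion proved by Becker and Breuillard \cite{BeB} over prime fields, outside a sparse set of primes.

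We make the exponent linear, for all types and all fields.

\begin{thm}\label{diam}
If $L$ is a finite simple group of Lie type of rank $r$ and $S$ is a symmetric generating set of $L$, then
$$\diam\Gamma(L,S)\le C(r)\big(\log|L|\big)^{cr},$$
where $c$ is absolute and $C(r)$ depends only on $r$.
\end{thm}

\section{Results on growth}

The polylogarithmic bounds of \cite{PS,BGT} come from the following product theorem.

\begin{thm}[Pyber--Szab\'o, Breuillard--Green--Tao]
A generating set $A$ of a finite simple group $L$ of Lie type of rank $r$ satisfies $A^3=L$ or $|A^3|\gg|A|^{1+\e}$, with $\e>0$ and the implied constant depending only on $r$.
\end{thm}

Pyber and Szab\'o showed that $\e$ has to decrease with $r$. The explicit dimensional estimates of \cite{BDH1,BDH2} involve powers $A^m$ with $m$ increasing rapidly with $r$, and the true order of $\e$ seems not to have been known. Our main result determines it.

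\begin{thm}\label{main}
There is an absolute constant $c>0$ such that a generating set $A$ of a finite simple group $L$ of Lie type of rank $r$ satisfies $A^3=L$ or
$$|A^3|\gg|A|^{1+c/r^2},$$
where the implied constant depends only on $r$.
\end{thm}

Theorem \ref{diam} needs faster growth than this, and most sets have it. Apart from the Tits group, which we may ignore, $L$ is the quotient by its centre of the group $\tilde L$ of fixed points of a Steinberg endomorphism of a simply connected simple algebraic group $G$. By the rank of $L$ we mean the rank of $G$. For each root system we fix a matrix realisation of $G$ over $\mathbb Z$. A subset of $G$ is \emph{$N$-dense} if every polynomial of degree at most $N$ which vanishes on it vanishes on $G$. A subset of $L$ is $N$-dense if its preimage in $\tilde L$ is.

\begin{thm}\label{dense}
There are an absolute constant $c>0$ and numbers $N(r)$ such that an $N(r)$-dense generating set $A$ of $L$ satisfies $A^3=L$ or $|A^3|\ge|A|^{1+c/r}$.
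\end{thm}

Two simple examples show that both exponents have the right order. Let $L=PSL(r+1,q)$, where $r\ge2$ is fixed and $q$ is large.

First let $A$ consist of a Borel subgroup $B$, representatives $s_1,\dots,s_r$ of the simple reflections, and their inverses. Then $A^3$ is covered by the double cosets $Bs_iB$, of size $q|B|$, and $O(r^3)$ translates of $B$. Hence $A^3\ne L$ and $|A^3|\ll q|A|\ll|A|^{1+2/(r^2+3r)}$.

Next let $Y$ be an $N$-dense generating set of bounded size (see (F1) and (F2) below, applied to a generating pair), and let $A$ be the union of $Y$ and the image of $H=SL(r,q)$. The last diagonal entry is constant on each double coset $HyH$, so $|A^3|\ll|L|/q$. Thus $A^3\neq L$, while $|L|\ll|A|^{1+O(1/r)}$.

Our proofs use ultraproducts and give no values for $C(r)$, $N(r)$ or the implied constant in Theorem \ref{main}. In particular we do not prove that this implied constant can be taken to be $1$. For the same reason the explicit bounds of \cite{BDH1,BDH2,HMPQ} remain of interest when $q$ is small in terms of $r$. Babai's conjecture itself remains open.

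\section{Methods}

From now on $G$ is a simply connected simple algebraic group of rank $r$ over an algebraically closed field, and $D=\dim G$. Note that $D\le4r^2$. Constants implied by $O(\cdot)$ are absolute. We put $A_\pm=A\cup A^{-1}\cup\{1\}$. The results above follow from two statements about finite subsets $A$ of $G$.

\begin{thm}\label{A}
There is an absolute constant $c>0$ such that for all $r$ and $N$ there is an $N'$ with the following property. If $|A|\ge N'$, the group $\langle A\rangle$ is $N'$-dense and $|A^3|\le|A|^{1+c/r^2}$, then $A$ is $N$-dense.
\end{thm}

\begin{thm}\label{B}
There are absolute constants $c,C>0$ such that for all $r$ and $0<\kappa\le c/r$ there is an $N$ with the following property. If $A$ is $N$-dense and $|A^3|\le|A|^{1+\kappa}$, then $|\langle A\rangle|\le|A|^{1+C\kappa}$.
\end{thm}

Let us describe the two ideas of the proof. The first is to replace repeated escape from subvarieties, each step of which costs a power of $|A^3|/|A|$, by a single inequality. We attach to $A$ a chain of varieties $W_1\supseteq W_2\supseteq\cdots$, in the manner of a Harder--Narasimhan filtration, such that $\sum\dim W_i$ measures $\log|A|$. For $a\in A$, the \emph{total} increase in dimension from $W_i$ to $W_iaW_i'$, where $W_i'$ is a copy of $W_i$, is controlled by $\log(|A^3|/|A|)$. So most $W_i$ are cosets of subgroups which are almost normalised by $A$. This leads to Theorem~\ref{A}. For dense sets it also gives a Larsen--Pink inequality \cite{LP,HW,BGT,PS} whose loss is an absolute power of $|A^3|/|A|$.

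The second idea replaces the dichotomy for maximal tori used in \cite{PS0,BGT}, which cannot tolerate an error larger than $|A|^{1/D}$. We show instead that an element $g$ of a slightly larger set is algebraic over four elements of $A_\pm^2$, which are found in centralisers. This tolerates an error of $|A|^{cr/D}$. That centralisers are large is Helfgott's observation \cite{He}.

We use four known facts.
\begin{enumerate}[(F1)]
\item If $\langle A\rangle$ is $N$-dense, then so is $A_\pm^m$ for some $m=m(r,N)$. This is escape from subvarieties \cite{EMO,BDH1}. Indeed, the spaces of functions on $G$ of degree at most $N$ which vanish on $A_\pm^k$ decrease with $k$. Once two consecutive ones agree, they are invariant under $\langle A\rangle$ and hence zero.
\item $\tilde L$ is $N$-dense if $|L|$ is large in terms of $r$ and $N$ (\cite[\S5]{BGGT}, see also \cite[\S3]{LP}).
\item There is an absolute $c_0>0$ such that $A\subseteq L$ and $|A|>|L|^{1-c_0/r}$ imply $A^3=L$. Indeed, $|A|>|L|/k^{1/3}$ suffices, where $k$ is the least degree of a non-trivial complex representation \cite{Gow,NP}, and $\log k\ge c\,r^{-1}\log|L|$ for an absolute $c>0$ by \cite{LS}.
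\item If $|A^3|\le K|A|$, then $|A_\pm^8|\le(2K)^{O(1)}|A|$. Also $A_\pm^7\subseteq YA_\pm^2$ for some $Y$ with $|Y|\le|A_\pm^8|/|A|$. These are Ruzsa's inequality and covering lemma \cite[\S3]{Tao}.
\end{enumerate}

\begin{proof}[Proof of Theorems \ref{dense}, \ref{main} and \ref{diam}]
Passing to the preimage in $\tilde L$ multiplies $|A|$ and $|A^3|$ by the same factor, which is at most $r+1$. An $N$-dense subset of $G$ has more than $N$ elements. Take $\kappa=c/r$ with $c$ small, and let $N(r)$ be large. If $A$ is an $N(r)$-dense generating set with $|A^3|<|A|^{1+\kappa}$, then Theorem \ref{B} gives $|L|\le|A|^{1+2C\kappa}$, and $A^3=L$ by (F3). This proves Theorem \ref{dense}.

In Theorem \ref{main} we may assume that $|A|$ is large in terms of $r$. If $|A^3|\le|A|^{1+c/r^2}$ with $c$ small, then $A$ is $N(r)$-dense by (F2) and Theorem \ref{A}. Now Theorem \ref{dense} gives $A^3=L$.

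In Theorem \ref{diam} we may assume that $|L|$ is large in terms of $r$. By (F1) and (F2) the set $A=S_\pm^m$ is $N(r)$-dense for some $m=m(r)$, and so are its powers. Hence $|A^{3^k}|\ge|A|^{(1+c/r)^k}$ as long as $A^{3^k}\ne L$. So $A^{3^k}=L$ for some $k=O(r\log\log|L|)$, and the diameter is at most $3^km$.
\end{proof}

\section{Lemmas on algebraic groups}

Fix a non-trivial irreducible $G$-module $V$ of dimension $n\le31r$. The kernel of the action is finite. Subgroups in this section are closed.

\begin{lem}\label{chain}
A strictly increasing chain of connected reductive subgroups of $G$ has at most $8r$ steps.
\end{lem}

\begin{proof}
For a connected reductive group $M$ let $f(M)$ be the greatest number of steps in such a chain in $M$. Let $t(M)$ be the number of simple factors plus the dimension of the centre. We show by induction that $f(M)\le8\rk M-4t(M)$. This is clear if $\rk M\le1$. If $M$ has a proper non-trivial connected normal subgroup $M_1$, use $f(M)\le f(M_1)+f(M/M_1)$ and the additivity of $\rk$ and $t$.

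Let $M$ be simple of rank $\rho\ge2$. Simple groups of rank $\rho$ have at most four different dimensions. So after at most four steps down a chain we meet a group $M'$ with $\rk M'<\rho$ or $t(M')\ge2$. Then $f(M')\le8\rho-8$, and hence $f(M)\le8\rho-4$.
\end{proof}

The first half of the next proof gives a weak form of a result of Laffey \cite{La}.

\begin{lem}\label{few}
Let $\Sigma\subseteq G$ generate a Zariski dense subgroup and let $R\neq1$ be a connected subgroup. There is a set $S\subseteq\Sigma$ with $|S|=O(r)$ such that $\langle S\rangle$ is irreducible on $V$ and $\langle R,S\rangle$ is Zariski dense.
\end{lem}

\begin{proof}
For $S\subseteq\Sigma$ view $V$ as a module over the algebra generated by $S$. Let $\lambda(S)\le2n$ be the composition length of $V$ plus that of its socle. Suppose $S\subseteq S'$. Each simple $S'$-module contains a simple $S$-module, so neither length increases. If $\lambda(S')=\lambda(S)$, then the simple summands of the $S'$-socle are simple for $S$ and span the $S$-socle. In that case every homogeneous component of the $S$-socle is $S'$-invariant.

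Thus, unless $V$ is a direct sum of isomorphic simple $S$-modules, we can decrease $\lambda$ by adding an element of $\Sigma$ which moves such a component. If $V$ is the direct sum of $k>1$ isomorphic simple modules, then $S$ generates an algebra of dimension $(n/k)^2$. Add an element of $\Sigma$ outside it. Either $\lambda$ decreases, or the length is still $k$ and $V$ is no longer such a sum. So $\lambda$ decreases at least every second step, and we reach an irreducible set $S$ with $|S|\le4n$.

The identity component of the closure of $\langle R,S\rangle$ is now non-trivial, and it is reductive by irreducibility. If it is not $G$, some element of $\Sigma$ does not normalise it, and adding this element to $S$ enlarges it. By Lemma \ref{chain} this happens at most $8r$ times.
\end{proof}

For a subgroup $H$ and $a\in G$ put
$$d_a(H)=\dim H-\dim(H\cap aHa^{-1})=\dim HaH-\dim H.$$

\begin{prop}\label{move}
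Let $R$ and $S$ be as in Lemma \ref{few}. Every connected subgroup $H$ with $R\le H\ne G$ satisfies $\dim H\le6n\sum_{a\in S}d_a(H)$.
\end{prop}

\begin{proof}
Let $j=\sum_{a\in S}d_a(H)$. Call a connected group \emph{rigid} if it has no proper subgroup of codimension at most $j$. For $a\in S$ the groups $H$, $H\cap aHa^{-1}$ and $aHa^{-1}$ contain the same rigid subgroups. So the group generated by the rigid subgroups of $H$ is normalised by $S$ and by $R$. It is therefore normal in $G$, and hence trivial. In particular $H$ is not rigid, so $j\ge1$.

We claim that each simple quotient $Q$ of $H$ has rank at most $j$. Let $M\le H$ be a minimal connected subgroup mapping onto $Q$. It has a proper subgroup $M_1$ of codimension at most $j$. Let $M_2$ be the kernel of the action of $M$ on $M/M_1$. A torus acting faithfully on an irreducible variety has trivial generic stabiliser, so $\rk M/M_2\le j$. By minimality $M_2$ has finite image in $Q$, and the claim follows.

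For a subgroup $M$ and a subspace $U\le V$ let $M_U$ be the pointwise stabiliser. For $t>0$ consider
$$\phi_M(t)=\max_U\big(\dim M_U-t\codim U\big).$$
If $M'\le M$, then $M_UM'_{U'}\subseteq M_{U\cap U'}$ and $M_U\cap M'_{U'}=M'_{U+U'}$. Hence
$$\dim M_U+\dim M'_{U'}\le\dim M_{U\cap U'}+\dim M'_{U+U'}.$$
So if $U$ is a maximiser for $M$ and $U'$ is one for $M'$, then $U+U'$ is one for $M'$. It follows that there is a largest maximiser $U_M(t)$, and that $U_M(t)\subseteq U_{M'}(t)$. The function $\phi_M$ is piecewise linear and goes from $\dim M$ to $0$. Its derivative is $-\codim U_M(t)$ outside a finite set, so
\begin{equation}\label{int}
\dim M=\int_0^\infty\codim U_M(t)\,dt.
\end{equation}
Therefore $U_M(t)=U_{M'}(t)$ outside a set of measure at most $\dim M-\dim M'$. Comparing $H$ and $aHa^{-1}$ with their intersection, we get $aU_H(t)=U_H(t)$ outside a set of measure at most $2d_a(H)$. As $S$ is irreducible, $U_H(t)$ is $0$ or $V$ outside a set of measure at most $2j$.

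Finally let $U$ be a simple $H$-submodule of $V$. The group $H/H_U$ is reductive of rank at most $\dim U$, and its simple factors have rank at most $j$. So $\dim H/H_U\le4j\dim U$, which shows that $U_H(t)\ne0$ for $t>4j$. Now \eqref{int} gives $\dim H\le(4j+2j)n$.
\end{proof}

The submodularity argument in the next proof is a known one, see \cite{ABRS,Lin}.

\begin{lem}\label{expand}
Let $W,W'\subseteq G$ be irreducible closed sets of dimension $d$, and let $\mu=\min(d,D-d)$. For all $a$ in a non-empty open subset of $G$ we have $\dim WaW'\ge d+\mu/124$.
\end{lem}

\begin{proof}
The function $a\mapsto\dim WaW'$ takes its maximum on a non-empty open set, so it is enough to find one $a$. Translating $W$ on the left and $W'$ on the right, we may assume that $1$ is a smooth point of both. Let $\mu>0$. If $\dim WaW'=d$ for all $a$, then the closure of $WaW'$ equals both $Wa$ and $aW'$, which makes $W$ a normal subgroup. So the maximum is at least $d+1$. This settles the case $r\le8$, where $D\le248$.

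Let $r>8$, so that $G$ is classical. A submodule of the Lie algebra $\fg$ is an ideal, and is a sum of weight spaces whose roots form a union of Weyl group orbits. If it has no roots, then it is central and has dimension at most $2$. If it has all roots, then it is $\fg$. The roots which involve two of the standard coordinates form one orbit, of size at least $3D/4$. In types $B$ and $C$, the Chevalley relations show that an ideal with the long roots also has the short ones, and conversely if the characteristic is not $2$. Hence:
\begin{enumerate}[i)]
\item except for type $B$ in characteristic $2$, each submodule of $\fg$ has dimension at most $2$ or at least $3D/4$;
\item except for type $C$ in characteristic $2$, the same holds for $\fg^*$.
\end{enumerate}
In characteristic $2$ the groups of types $B_r$ and $C_r$ are related by a bijective isogeny, so we may use whichever of them we like.

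Let $\fw,\fw'\le\fg$ be the tangent spaces of $W,W'$ at $1$. Then $\dim WaW'\ge\dim(\fw+a\fw')$. If $d\le D/2$, put $X=\fw$ and $X'=\fw'$. Otherwise let $X,X'$ be their annihilators in $\fg^*$. Both have dimension $\mu$. For subspaces $U$ of the module in question let
$$\psi(U)=\min_{a\in G}\dim(U\cap aX')-\tfrac23\dim U.$$
The minimum is attained for generic $a$, so $\psi(U+U')+\psi(U\cap U')\ge\psi(U)+\psi(U')$. As $\psi$ is $G$-invariant, its largest maximiser is a submodule. By i) or ii) the maximum is at most $2$. So $\dim(X\cap aX')\le2+2\mu/3$ for some $a$, which means that $\dim(\fw+a\fw')\ge d+\mu/3-2$. Finally $\max(1,\mu/3-2)\ge\mu/9$.
\end{proof}

We shall use two results of Steinberg, see \cite{St}. The centraliser of a semisimple element of $G$ is connected and reductive. In a connected reductive group of rank $r$, the elements whose semisimple part lies in a given conjugacy class form a closed set of codimension $r$.

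\begin{lem}\label{levi}
There is a non-empty open set $\Omega\subseteq G^4$ such that for $(b_1,\dots,b_4)\in\Omega$ the centralisers $T_i=\CC_G(b_i)$ are maximal tori, and $\bigcap_i\CC_G(S_i)$ is finite for all subtori $S_i\le T_i$ of codimension at most $r/10$.
\end{lem}

\begin{proof}
Fix a maximal torus $T$. The centralisers of its subtori of codimension at most $r/10$ form a finite set $\mathcal M$. The root system of a group in $\mathcal M$ has rank at most $r/10$. So either it is empty, or $G$ is classical and its roots involve at most $r/5$ of the standard coordinates. After a permutation of the coordinates, any two such systems are disjoint. Thus any two members of $\mathcal M$ have conjugates whose intersection has identity component $T$.

Also $T\cap uTu^{-1}$ is central if $u$ is a regular unipotent element of a Borel subgroup containing $T$. Hence for $M_1,\dots,M_4\in\mathcal M$ the group $\bigcap g_iM_ig_i^{-1}$ is finite for some $(g_i)\in G^4$. This is an open condition, so on a non-empty open set $\Omega_0$ it holds for all choices of the $M_i$. The tuples $(g_it_ig_i^{-1})$ with $(g_i)\in\Omega_0$ and $t_i\in T$ regular form a dense constructible set, which contains the required $\Omega$.
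\end{proof}

\section{The filtration}\label{filt}

Fix a root system and a number $\kappa>0$. Let $A_\nu\subseteq G(K_\nu)$ be finite sets, over algebraically closed fields $K_\nu$, with $|A_\nu|\to\infty$ and $|A_\nu^3|\le|A_\nu|^{1+\kappa}$. Take ultraproducts $K$ and $A\subseteq G=G(K)$ along a non-principal ultrafilter. The \emph{coarse dimension} of an internal set $X=\prod X_\nu$ is
$$\delta(X)=\lim\log|X_\nu|/\log|A_\nu|.$$
Thus $\delta(A)=1$, $\delta(A^3)\le1+\kappa$, and $\delta(A_\pm^8)\le1+O(\kappa)$ by (F4).

Choose a countable set $A_0\subseteq A$ with the same Zariski closure as $A$. Let $k_0$ be the algebraically closed field generated by the entries of its elements. Parameter sets $E\subseteq K$ are countable, and are tacitly assumed to contain $k_0$. For a finite tuple $x$ let $\delta(x/E)$ be the infimum of $\delta(X)$ over the $E$-definable sets $X\ni x$, and write $\delta(x)$ if $E=k_0$.

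We use Hrushovski's formalism \cite{Hr}. A self-contained account is in \cite[\S2.1]{BaB}, where the characteristic plays no role. One can choose a countable language, extending that of rings and containing predicates for any given countable family of internal sets, such that the following hold.
\begin{enumerate}[(D1)]
\item $\delta(x/E)$ depends only on the type of $(x,E)$, and
$\delta(x,y/E)=\delta(x/E)+\delta(y/E,x)$.
\item A non-empty $E$-definable set $X$ contains an $x$ with $\delta(x/E)=\delta(X)$. If $E\subseteq E'$, then for every $x$ there is an $x'$ of the same type over $E$ with $\delta(x'/E')=\delta(x/E)$.
\end{enumerate}
We only consider tuples of finite coarse dimension. We say that $x$ is \emph{independent} of $E'$ over $E$ if $\delta(x/E,E')=\delta(x/E)$. By (D1) this relation is symmetric for tuples, passes to subtuples, and is preserved when a subtuple is moved into $E$.

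Let $\dim(x/E)$ be the transcendence degree of $k_0(E,x)$ over $k_0(E)$. It is the dimension of the \emph{locus} of $x$, the smallest closed set containing $x$ and defined over the algebraic closure of $k_0(E)$. The locus is irreducible. If $\dim(x/E)=0$ then $\delta(x/E)=0$, so replacing $E$ by this algebraic closure changes neither $\delta$ nor $\dim$. For $s\ge0$ put
$$\Delta_s(x/E)=\delta(x/E)-s\dim(x/E).$$
This is additive as in (D1). Tuples with $\Delta_s=0$ correspond to the coherent tuples of \cite{BaB}.

We say that $x$ is \emph{$s$-spread} over $E$ if $\Delta_s(x/E')\le\Delta_s(x/E)$ for all $E'\supseteq E$. By saturation this depends only on the type of $(x,E)$. It implies that $\Delta_s(x/E)\ge0$, and that $x$ is $s'$-spread for $s'\le s$.

\begin{lem}\label{spread}\leavevmode
\begin{enumerate}[a)]
\item For $x\in A_\pm^2$ and any $E,s$ there is a finite tuple $u$ of elements of $A_\pm^2$ such that $x$ is $s$-spread over $E,u$ and $\Delta_s(x/E,u)\ge\Delta_s(x/E)$.
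\item Let $s>0$, and let $x$ be $s$-spread over $E$ and independent of $E'\supseteq E$ over $E$. Then $\dim(x/E')=\dim(x/E)$ and $x$ is $s$-spread over $E'$.
\item If $x$ is $s$-spread over $E$ and $y$ is $s$-spread over $E,x$, then every tuple $z$ from $k_0(E,x,y)$ is $s$-spread over $E$.
\item Let $\eta>0$ and $E_0\subseteq\dots\subseteq E_l$, and let $z$ be $i\eta$-spread over $E_i$ for $i<l$. Then
$$\delta(z/E_0)\ge\eta\sum_{i=1}^l\dim(z/E_i)+\Delta_{l\eta}(z/E_l).$$
\end{enumerate}
\end{lem}

\begin{proof}
a) Suppose that $\Delta_s(x/E')>\Delta_s(x/E)$ for some algebraically closed field $E'\supseteq E$. The locus $W$ of $x$ over $E'$ is cut out by polynomials of some degree $e$. Consider the tuples $u$ of elements of $A_\pm^2\cap W$, of a large fixed length, such that every polynomial of degree at most $e$ vanishing on $u$ vanishes on $A_\pm^2\cap W$. They form a non-empty $E'$-definable set. Choose $u$ in it independent of $x$ over $E'$.

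The common zeros of these polynomials form a set which is defined over $u$, contains $x$ and lies in $W$. So $\dim(x/E,u)\le\dim(x/E')$, while $\delta(x/E,u)\ge\delta(x/E',u)=\delta(x/E')$. Hence $\Delta_s(x/E,u)>\Delta_s(x/E)$, and the dimension must have dropped. Repeat this at most $D$ times.

b) This is immediate from the definition.

c) By additivity $v=(x,y)$ is $s$-spread over $E$. Given $E'\supseteq E$, use (D2) to replace $v$ by a tuple of the same type over $E,z$ with $\delta(v/E',z)=\delta(v/E,z)$. Then $\Delta_s(v/E',z)\ge\Delta_s(v/E,z)$, so
$$\Delta_s(z/E')=\Delta_s(v/E')-\Delta_s(v/E',z)\le\Delta_s(v/E)-\Delta_s(v/E,z)=\Delta_s(z/E).$$

d) Add up the inequalities
\[\Delta_{i\eta}(z/E_i)\ge\Delta_{i\eta}(z/E_{i+1})=\Delta_{(i+1)\eta}(z/E_{i+1})+\eta\dim(z/E_{i+1}).\qedhere\]
\end{proof}

Put $\eta=\kappa/D$ and fix an integer $k>1/\eta$. Choose $x\in A$ with $\delta(x)=1$. By Lemma \ref{spread} a) there are finite tuples $\emptyset=u_0\subseteq u_1\subseteq\dots\subseteq u_k$ such that $x$ is $i\eta$-spread over $u_i$ and $\Delta_{i\eta}(x/u_i)\ge\Delta_{i\eta}(x/u_{i-1})$. Let $W_i$ be the locus of $x$ over $u_i$ and $d_i=\dim W_i$. Since $\Delta_{k\eta}(x/u_k)\ge0$, we have $d_k=0$.

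Let $(x',u_k')$ have the same type as $(x,u_k)$ and be independent of it. Let $W_i'$ be the locus of $x'$ over $u_i'$. It also has dimension $d_i$.

\begin{prop}\label{key}
For every $a\in A_0\cup\{1\}$ we have
$$1-\kappa\le\eta\sum_{i=1}^kd_i\le\eta\sum_{i=1}^k\dim W_iaW_i'\le1+\kappa.$$
\end{prop}

\begin{proof}
Summing $\delta(x/u_{i-1})-\delta(x/u_i)\le i\eta(d_{i-1}-d_i)$ gives $1\le\eta\sum_{i=0}^kd_i$. As $\eta d_0\le\kappa$, the first inequality follows. The second is obvious.

Let $E_i=(u_i,u_i')$ and $z=xax'$. For $i\ge1$, Lemma \ref{spread} b) shows that $x$ is $i\eta$-spread over $E_i$ and $x'$ is $i\eta$-spread over $E_i,x$, both with dimension $d_i$. So the locus of $(x,x')$ over $E_i$ is $W_i\times W_i'$, and $\dim(z/E_i)=\dim W_iaW_i'$. By part c), $z$ is $i\eta$-spread over $E_i$. Since $\delta(z)\le\delta(A^3)\le1+\kappa$, part d) with $l=k$ gives the last inequality.
\end{proof}

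In particular, for each $a\in A_0\cup\{1\}$,
\begin{equation}\label{L1}
\eta\sum_{i=1}^k\big(\dim W_iaW_i'-d_i\big)\le2\kappa.
\end{equation}

\section{Sets which are not dense}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\kappa=c/r^2$. If the theorem fails for some $r$ and $N$, take counterexamples $A_\nu$ for $N'=\nu$, all with the same root system, and form $A$ as in Section \ref{filt}. Then $A$ is not Zariski dense. Its closure is defined over $k_0$, so $W_i\ne G$ for all $i$. On the other hand $\langle A\rangle$ is Zariski dense by (F1), and hence so is $\langle A_0\rangle$.

Call an index $i\ge1$ \emph{good} if $\dim W_iW_i'=d_i$. By \eqref{L1} with $a=1$, the other indices contribute at most $2\kappa D$ to $\eta\sum d_i$. For good $i$ the closure of $W_iW_i'$ equals both $xW_i'$ and $W_ix'$. So $H_i=x^{-1}W_i=W_i'x'^{-1}$ is closed under multiplication, and is a proper connected closed subgroup. Moreover $\dim W_iaW_i'-d_i=d_a(H_i)$.

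The groups $H_i$ form a chain. Apply Lemma \ref{few} to $\Sigma=A_0$ and the smallest non-trivial group $R$ in the chain. (If there is none, the good indices contribute nothing.) By Proposition \ref{move} and \eqref{L1},
$$\eta\sum_{i\text{ good}}d_i\le6n\sum_{a\in S}\eta\sum_{i\text{ good}}d_a(H_i)\le12n|S|\kappa=O(r^2\kappa).$$
Now Proposition \ref{key} gives $1-\kappa\le O(r^2\kappa)$, which is false if $c$ is small.
\end{proof}

\section{Dense sets}

We keep the notation of Section \ref{filt} and now assume that $A$, and hence $A_0$, is Zariski dense in $G$. Write $\Delta=\Delta_{1/D}$. The first step is a Larsen--Pink inequality with an error which does not grow with the rank.

\begin{prop}\label{LP}
For all $y\in A_\pm^2$ and all $E$ we have $\Delta(y/E)\le O(\kappa)$.
\end{prop}

\begin{proof}
Choose $a\in A_0$ which satisfies Lemma \ref{expand} for all the pairs $W_i,W_i'$. Then \eqref{L1} gives $\eta\sum\min(d_i,D-d_i)=O(\kappa)$. Let $l$ be the number of indices $i\ge1$ with $d_i>D/2$, and let $s=l\eta$. By Proposition \ref{key},
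$$\eta\sum_{i=1}^ld_i\ge1-O(\kappa)\qquad\text{and}\qquad sD\le1+O(\kappa).$$
By the second inequality it is enough to show that $\Delta_s(y/E)\le O(\kappa)$. By Lemma \ref{spread} a) we may assume that $y$ is $s$-spread over $E$.

Replace $(x,u_k)$ by a tuple of the same type which is independent of $E,y$. Put $E_i=(E,u_i)$ and $z=xy$. For $1\le i\le l$, Lemma \ref{spread} b) shows that $y$ is $s$-spread over $E_i$, and that $x$ is $i\eta$-spread over $E_i,y$ with dimension $d_i$. Hence $z$ is $i\eta$-spread over $E_i$, and $\dim(z/E_i)\ge\dim(z/E_i,y)=d_i$. Furthermore
$$\Delta_s(z/E_l)\ge\Delta_s(z/E_l,x)=\Delta_s(y/E_l,x)\ge\Delta_s(y/E).$$
By Lemma \ref{spread} d),
\[1+O(\kappa)\ge\delta(z)\ge\eta\sum_{i=1}^ld_i+\Delta_s(y/E)\ge1-O(\kappa)+\Delta_s(y/E).\qedhere\]
\end{proof}

\begin{lem}\label{cent}
If $h\in G$ and $\delta(A_\pm^2hA_\pm)\le1+t$, then
$$\delta\big(A_\pm^2\cap\CC_G(h)\big)\ge\dim\CC_G(h)/D-t-O(\kappa).$$
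\end{lem}

\begin{proof}
Let $X=\{aha^{-1}:a\in A\}$. Choose $v\in X$ with $\delta(v/h)=\delta(X)$, and then $y\in A$ with $\delta(y/h,v)=1$. Put $w=yv\in A_\pm^2hA_\pm$. Since $y^{-1}w$ is conjugate to $h$, we have $\dim(y/h,w)\le D-\dim\CC_G(h)$. So by Proposition \ref{LP},
$$\delta(X)+1=\delta(w/h)+\delta(y/h,w)\le(1+t)+\big(1-\dim\CC_G(h)/D\big)+O(\kappa).$$
It remains to note that $|A|\le|X|\,|A^{-1}A\cap\CC_G(h)|$.
\end{proof}

The next statement takes the place of the dichotomy for tori. It shows that a set which is not too much larger than $A$, even after multiplication by $A$ on both sides, is in fact very close to $A$ in size.

\begin{prop}\label{gap}
There are absolute constants $c_1,C_1>0$ such that if $\kappa\le c_1/r$ and $B\subseteq G$ is a definable set with $\delta(A_\pm^3BA_\pm)\le1+r/(100D)$, then $\delta(B)\le1+C_1\kappa$.
\end{prop}

\begin{proof}
As $D\le4r^2$, we can choose $c_1$ so that each term $O(\kappa D)$ below is at most $r/100$. Take $g\in B$ with $\delta(g)=\delta(B)$, and let $F$ be the algebraic closure of $k_0(g)$. Choose $a_1,\dots,a_4\in A_0$ such that the elements $b_i=a_ig$ form a point of the set $\Omega$ of Lemma \ref{levi}. The tori $T_i=\CC_G(b_i)$ are defined over $F$.

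By Lemma \ref{cent} there is a $z_i\in A_\pm^2\cap T_i$ with $\delta(z_i/F)\ge0.99\,r/D-O(\kappa)$. By Proposition \ref{LP} we have $\dim(z_i/F)\ge r-r/20$. Let $H_i=\CC_G(z_i)$ and let $Z_i$ be its centre. The group $H_i$ is generated by $T_i$ and some root subgroups, and $Z_i$ is the intersection of the kernels of the corresponding roots. So both are defined over $F$. As $z_i\in Z_i$, we get $\dim Z_i\ge r-r/20$.

Now apply Lemma \ref{cent} to $h=z_i$. Since $z_i\in A_\pm^2$, we may take $t=O(\kappa)$. Thus we can choose, one after the other, elements $y_i\in A_\pm^2\cap H_i$ with
$$\delta(y_i/F,y_1,\dots,y_{i-1})\ge\dim H_i/D-O(\kappa).$$
This has two consequences. First, $y=(y_1,\dots,y_4)$ satisfies
\begin{equation}\label{rich}
\Delta(y/g)\ge-O(\kappa).
\end{equation}
Secondly, $\dim(y_i/F)\ge\dim H_i-r/20$ by Proposition \ref{LP}.

We claim that $g$ is algebraic over $k_0(y)$. Let $\sigma_i\in H_i$ be the semisimple part of $y_i$, and let $Y_i$ be the centre of $\CC_G(\sigma_i)$. Some $H_i$-conjugate $Y$ of $Y_i$ is an intersection of kernels of roots in $T_i$, and so is defined over $F$. The elements of $H_i$ whose semisimple part is $H_i$-conjugate into $Y$ form a set which is defined over $F$, contains $y_i$, and has dimension at most $\dim H_i-r+\dim Y$. Hence $\dim Y_i\ge r-r/20$.

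The torus $Z_i^\circ$ centralises $\sigma_i$, so it commutes with the torus $Y_i^\circ$. Their product is a torus and has dimension at most $r$. Therefore $S_i=(Z_i\cap Y_i)^\circ$ is a subtorus of $T_i$ of codimension at most $r/10$. All subtori of $Y_i^\circ$ are defined over the algebraic closure of $k_0(y_i)$, hence so is $M_i=\CC_G(S_i)$. Since $a_ig\in M_i$, we have
$$g\bigcap_iM_i=\bigcap_ia_i^{-1}M_i.$$
The left-hand side contains $g$ and is finite by Lemma \ref{levi}. The right-hand side is defined over the algebraic closure of $k_0(y)$. This proves the claim.

By the claim, Proposition \ref{LP} and \eqref{rich},
$$\Delta(g)=\Delta(g,y)-\Delta(y/g)=\Delta(y)-\Delta(y/g)\le O(\kappa).$$
As $\dim(g/k_0)\le D$, this gives $\delta(B)=\delta(g)\le1+O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $C=2C_1$, and suppose that the theorem fails for some $r$ and $\kappa\le c/r$. Take counterexamples $A_\nu$ for $N=\nu$, all with the same root system. Their ultraproduct $A$ is Zariski dense. Let $m_\nu$ be the least integer such that $B_\nu=(A_\nu)_\pm^{m_\nu}$ has more than $|A_\nu|^{1+C\kappa}$ elements. Let $B=\prod B_\nu$, and include a predicate for $B$ in the language. Then $\delta(B)\ge1+2C_1\kappa$.

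By (F4), for $m\ge3$ we have $(A_\nu)_\pm^{m+4}\subseteq Y_\nu(A_\nu)_\pm^{m-1}$, where $\delta(\prod Y_\nu)=O(\kappa)$. The minimality of $m_\nu$ now gives $\delta(A_\pm^3BA_\pm)\le1+O(\kappa)$. If $m_\nu\le2$, the same bound follows directly from (F4). For small $c$ it is at most $1+r/(100D)$. So $\delta(B)\le1+C_1\kappa$ by Proposition \ref{gap}, a contradiction.
\end{proof}

\end{document}
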